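\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}[theorem]
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Lie}{Lie}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\X}{\mathbb X}
\newcommand{\V}{\mathbb V}
\newcommand{\cO}{\mathcal O}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\fS}{\mathfrak S}

\begin{document}
\title{Regular models of the Lubin--Tate and Drinfeld towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
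We construct equivariant regular models with simple normal crossings special fibre for all layers of the Lubin--Tate and Drinfeld towers, in every dimension and over every non-archimedean local field. They are toric resolutions of explicit blow-ups. On the Drinfeld side we prove that the normalization of Deligne's formal scheme in any layer has only toric singularities. As an application, Harris--Taylor Shimura varieties and $p$-adically uniformized varieties have such models at arbitrarily deep principal level.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Drinfeld \cite{Dr1,Dr2} attached two towers of \'etale coverings to a local field, one over the Lubin--Tate deformation space and one over the $p$-adic upper half space. They realize the local Langlands correspondence in their cohomology, and they govern the bad reduction of certain Shimura varieties \cite{HT,RZ}. The base of the first tower has a formally smooth model, and the base of the second has a semistable one. The higher layers are wildly ramified. In the Lubin--Tate tower, Drinfeld level structures give regular models, but the components of the special fibre are tangent to high order. In the Drinfeld tower one has only the normalization of the model of the base.

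Explicit models are known at the first layer. Yoshida \cite{Yo} obtained a generalized semistable model of the first Lubin--Tate covering by successive blow-ups. The first Drinfeld covering was described through Raynaud's group schemes by Teitelbaum \cite{Te}, Wang \cite{Wa}, Pan \cite{Pa} and Junger \cite{Ju}. Pappas--Rapoport \cite{PR} and Takaya \cite{Ta1} have recently developed general theories at depth zero. At positive depth, Weinstein \cite{We} constructed semistable models of Lubin--Tate curves, and in higher dimension one knows special affinoids with good reduction \cite{BW,Ta2}. General resolution theorems reach schemes of dimension three \cite{CP}. To our knowledge the following has been open beyond these cases.

\begin{question}\label{quest}
Does every layer of the two towers have an equivariant regular model whose special fibre is supported on a simple normal crossings divisor?
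\end{question}

We fix some notation. Let $F$ be a non-archimedean local field with integers $O$, uniformizer $\varpi$ and residue field $\mathbb F_q$ of characteristic $p$. Let $\breve O$ be the completed maximal unramified extension of $O$, and $k$ its residue field. Fix $d\geq2$ and $n\geq1$. Let $D$ be the central division algebra over $F$ of invariant $1/d$, with maximal order $O_D$ and uniformizer $\Pi$, where $\Pi^d=\varpi$. A flat scheme or formal scheme over $O$ is \emph{regular snc} if it is regular and its reduced special fibre is a simple normal crossings divisor. It is \emph{toroidal} if it is log regular with the special fibre as boundary (Definition \ref{tor}).

Let $R_n$ be the deformation ring, with Drinfeld level $\varpi^n$ structure, of the one-dimensional formal $O$-module of height $d$ over $k$. After choosing a coordinate, the level structure is a family of elements $x_v\in R_n$ indexed by $V=(O/\varpi^n)^d$. Drinfeld proved the following.

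\begin{theorem}[Proposition 4.3 of \cite{Dr1}]\label{dreg}
The ring $R_n$ is regular and flat over $\breve O$. For every basis $v_1,\dots,v_d$ of $V$, the elements $x_{v_1},\dots,x_{v_d}$ form a regular system of parameters.
\end{theorem}

For the Lubin--Tate tower, the answer to Question \ref{quest} is given by one blow-up.

\begin{theorem}\label{LT}
The normalized blow-up of $\Spec R_n$ along the product of the ideals $(x_v,x_w)$, for $v,w\in V\setminus\{0\}$, is toroidal. Hence $\Spec R_n$ has a projective $\GL_d(O)\times O_D^\times$-equivariant modification which is regular snc and has the same generic fibre.
\end{theorem}

Now let $\fX$ be Deligne's formal model over $\breve O$ of the upper half space in $\mathbb P^{d-1}$. It carries the universal special formal $O_D$-module $\X$. Its special fibre is a sum of divisors $Z_j$, $j\in\Z/d$, one for each type of vertex in the building. The $n$-th Drinfeld covering $\Sigma_n$ is the complement of $\X[\Pi^{n-1}]$ in $\X[\Pi^n]$ over the generic fibre. It is acted on by $G^0\times O_D^\times$, where $G^0=\{g\in\GL_d(F)\mid\det g\in O^\times\}$. Let $\fS_n$ be the normalization of $\fX$ in $\Sigma_n$. Put
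\begin{equation}\label{Ne}
N:=\max\{n,3d\},\qquad e:=(q^d-1)q^{N-1}.
\end{equation}
For $\nu\in\{0,\dots,e-1\}^d$ define an ideal sheaf, which contains $\varpi$, by
\[
\mathcal J_\nu:=\Big\{f\in\cO_{\fS_n}\ \Big|\ f^e\in\cO_{\fX}\big(-\textstyle\sum_j\nu_jZ_j\big)\cdot\cO_{\fS_n}\Big\}.
\]

\begin{theorem}\label{DR}
For all $F$, $d$ and $n$ the following holds.
\begin{enumerate}[label={\rm(\Alph*)}]
\item $\fS_n$ is finite and flat over $\fX$. It has toric singularities: its local ring at every closed point has a log regular chart.
\item The normalized blow-up of $\fS_n$ along $\prod_\nu\mathcal J_\nu$ is toroidal.
\item $\Sigma_n$ has a $G^0\times O_D^\times$-equivariant regular snc formal model, proper over $\fX$.
\end{enumerate}
\end{theorem}

The special fibres of these models are in general non-reduced, with multiplicities divisible by $p$. We do not prove that the towers have potentially semistable reduction.

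Both constructions are local, so they apply to projective varieties.

\begin{theorem}\label{SH}
The following varieties have projective regular snc models.
\begin{enumerate}[label={\rm(\Alph*)}]
\item The generic fibres of the Harris--Taylor schemes $X_{U^p,m}$ of \cite[\S III.4]{HT}, for sufficiently small $U^p$ and every level $m$ at $p$.
\item The quotients $\Gamma\backslash\Sigma_n$, for every $n$ and every torsion-free discrete cocompact subgroup $\Gamma\subset G^0$.
\end{enumerate}
\end{theorem}

Quotients as in (B) occur in the $p$-adic uniformization of Shimura varieties \cite{RZ,Va}.

Let us indicate how the proofs go. On the blow-up in Theorem \ref{LT} the torsion points are totally ordered by divisibility. Descending through this order, we write each of them as a unit times a monomial in a well chosen basis, and Zariski's main theorem identifies the blow-up with a toric chart. The order on torsion points goes back to Fargues \cite{Fa}. Bases adapted to it are used by Fukaya--Kato--Sharifi \cite{FKS}, following Pink and Fujiwara, at the cusps of Drinfeld modular varieties.

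For Theorem \ref{DR} there is no regular ring to start from. We extract $e$-th roots of the $Z_j$, as is done for tame levels in \cite{PR}, and rescale the coordinates of $\X$ by the sizes of the torsion points. Regularity then becomes the non-vanishing of a Jacobian determinant. This determinant is easy to compute where all the $Z_j$ meet. Up to a power and a unit it is a function on a union of proper varieties, so it vanishes nowhere. The final blow-up is an instance of the torification of Abramovich--de Jong \cite{AdJ,AT}.

Section \ref{pre} collects what we need on log regularity and on $\fX$. Theorem \ref{LT} is proved in \S\ref{lt}. The Jacobian argument occupies \S\ref{dr}, and Theorem \ref{DR} is deduced from it in \S\ref{proof}. Theorem \ref{SH} is proved in \S\ref{glob}.

\section{Preliminaries}\label{pre}

All schemes below are excellent. A bar denotes reduction modulo $\varpi$.

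\subsection{Notations and basic properties}

A \emph{chart} on a noetherian local ring $B$ is a multiplicative map $\alpha:P\to B$, where $P$ is a finitely generated saturated submonoid of a lattice. Put $P_0=\alpha^{-1}(B^\times)$. Let $I_\alpha$ be the ideal generated by $\alpha(P\setminus P_0)$, and $r_\alpha$ the rank of $P^{\rm gp}/P_0^{\rm gp}$. By \cite[(2.3)]{Ka},
\begin{equation}\label{ineq}
\dim B\leq\dim B/I_\alpha+r_\alpha.
\end{equation}

\begin{definition}\label{tor}
The chart is \emph{log regular} if $B/I_\alpha$ is regular and \eqref{ineq} is an equality. A flat $O$-scheme is \emph{toroidal} if each of its local rings has a log regular chart $\alpha$ such that $\alpha(P)$ is invertible exactly where $\varpi$ is. A $\varpi$-adic formal scheme is toroidal if the spectra of the rings of its affine open subsets are.
\end{definition}

\begin{theorem}[Kato, Nizio\l, Gabber]\label{kato}
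Let $\alpha:P\to B$ be a log regular chart.
\begin{enumerate}[label={\rm(\arabic*)}]
\item $B$ is normal, and $\alpha$ is log regular on every localization of $B$ at a prime \cite[(4.1), (7.1)]{Ka}.
\item If $P\subset P'\subset P^{\rm gp}$ with $P'$ finitely generated and saturated, then $B\otimes_{\Z[P]}\Z[P']$ is a subring of the fraction field of $B$, and $P'$ is a log regular chart at all its primes \cite[(8.2)]{Ka}.
\item A quasi-compact toroidal scheme has a projective modification which is regular snc and has the same generic fibre. This modification can be chosen to commute with isomorphisms and regular morphisms \cite[(10.4)]{Ka}, \cite[\S5]{Ni}, \cite[\S3.4]{IT}.
\end{enumerate}
\end{theorem}

By (1), being toroidal can be tested at closed points. The functoriality in (3) makes the modification equivariant, and allows it to be glued over a formal scheme.

\begin{lemma}\label{drop}
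If $\alpha:P'\oplus\N^I\to B$ is log regular, then so is its restriction $\alpha'$ to $P'$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{drop}]
We may discard the generators of $\N^I$ that map to units. Then $B/I_\alpha$ is regular of dimension $\dim B-r_{\alpha'}-|I|$. So the maximal ideal of $B/I_{\alpha'}$ is generated by $\dim B-r_{\alpha'}$ elements. By \eqref{ineq}, the dimension of $B/I_{\alpha'}$ is at least this number.
\end{proof}

\subsection{Geometry of Deligne's formal scheme}

Write $O_D=O_d[\Pi]$ with $O_d$ unramified of degree $d$ over $O$, so that $\Pi\zeta=\zeta^q\Pi$ for the $(q^d-1)$-th roots of unity $\zeta\in O_d$. The formal group $\X$ has dimension $d$. The ring $O$ acts on $\Lie\X$ through the structure map, and $\Lie\X$ is invertible over $O_d\otimes_O\cO_\fX$. The group scheme $\X[\Pi]$ is finite and flat of order $q^d$. We use Drinfeld's theorem in the following form; see \cite{Dr2}, \cite[3.61--3.72]{RZ}, and \cite{Ge} in equal characteristic.

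\begin{theorem}\label{omega}
The formal scheme $\fX$ is covered by affine open subsets $\fX_\eta$, indexed by the chains of lattices $\eta_0\subsetneq\dots\subsetneq\eta_d=\varpi^{-1}\eta_0$ in $F^d$ with $\wedge^d\eta_0=\wedge^dO^d$. Choose $z_i\in\eta_i\setminus\eta_{i-1}$ for $1\leq i\leq d$, and regard them as linear forms on $\mathbb P^{d-1}$.
\begin{enumerate}[label={\rm(\arabic*)}]
\item The functions $z_1/z_2,\dots,z_{d-1}/z_d,\varpi z_d/z_1$ define an open immersion of $\fX_\eta$ into $\Spf\breve O\langle a_1,\dots,a_d\rangle/(a_1\cdots a_d-\varpi)$.
\item Every irreducible component of $\bar\fX$ is projective and contains the origin of some $\fX_\eta$.
\item The $O_d$-eigenbundles $L_1,\dots,L_d$ of $\Lie\X$ are the lattices in $\cO(1)$ generated on $\fX_\eta$ by $z_1,\dots,z_d$. On them $\Pi$ acts by the inclusions $L_i\subset L_{i+1}$ and by $\varpi:L_d\to L_1$.
\end{enumerate}
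\end{theorem}

The $Z_j$ are the zero divisors of the $d$ maps in (3). Let $\Spf A\subset\fX_\eta$ be an affine open subset, and let $a_j\in A$ be any equations of the $Z_j$. A \emph{log derivation} is a $k$-derivation $\partial$ of $\bar A$ together with elements $\lambda_j\in\bar A$ such that $\partial a_j=\lambda_ja_j$. When $a_j$ is multiplied by a unit $c$, we replace $\lambda_j$ by $\lambda_j+\partial c/c$. For the equations in (1) the $\lambda_j$ are arbitrary and determine $\partial$. So log derivations form a vector bundle $\Theta$ of rank $d$ on $\bar\fX$, and each of them maps $\bar A$ into the ideal generated by the $a_j$.

\begin{lemma}\label{det}
On $\bar\fX$ we have $\det\Theta\cong\det\Lie\X$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{det}]
For the equations in (1), the sum $\sum\lambda_j$ defines a global surjection $\Theta\to\cO_{\bar\fX}$. Its kernel is dual to the reduction of $\Omega^1_{\fX/\breve O}(\log)$. So it suffices to trivialize $\Omega^{d-1}_{\fX/\breve O}(\log)\otimes L_1\otimes\dots\otimes L_d$. On $\fX_\eta$ this line bundle is generated by
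\[
z_1\cdots z_d\bigwedge_{i<d}d\log(z_i/z_{i+1})=\pm\sum_i(-1)^iz_i\,dz_1\wedge\dots\wedge\widehat{dz_i}\wedge\dots\wedge dz_d.
\]
This is $\pm\det(z_1,\dots,z_d)$ times the standard generator of $\Omega^{d-1}_{\mathbb P^{d-1}}(d)$. The $z_i$ form a basis of $\eta_d$, so their determinant lies in $\varpi^{-d}O^\times$ for every $\eta$. Thus $\varpi^{-d}$ times the standard generator is a global generator.
\end{proof}

\section{The Case of the Lubin--Tate Tower}\label{lt}

We prove a statement that covers Theorem \ref{SH}(A) as well. Let $\mathcal X$ be a flat $O$-scheme, either local or of finite type, whose generic fibre is regular. Let $\mathcal G$ be a one-dimensional $\varpi$-divisible $O$-module of height $d$ over $\mathcal X$, with a Drinfeld level structure $V\to\mathcal G[\varpi^n]$. Assume that at every closed point of the special fibre, the completed strict henselization of $\mathcal X$ is the universal deformation ring of these data. For $v\neq0$, let $E_v$ be the locus where the section indexed by $v$ vanishes. It is a Cartier divisor supported in the special fibre.

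\begin{proposition}\label{ltprop}
The normalized blow-up of $\mathcal X$ along the product of the ideals $\cO(-E_v)+\cO(-E_w)$, for $v,w\in V\setminus\{0\}$, is toroidal.
\end{proposition}

\subsection{Reduction to a local form}

Let $R$ be the local ring of $\mathcal X$ at a closed point of the special fibre. The $v\in V$ whose sections vanish at this point form a free direct summand $W\subset V$ of some rank $h\geq1$. For $v\in W\setminus\{0\}$ let $x_v\in R$ be an equation of $E_v$, and put $x_0=0$. We write $\sim$ for equality up to a unit of $R$.

\begin{lemma}\label{axioms}
The ring $R$ is regular, and the following holds.
\begin{enumerate}[label={\rm(\alph*)}]
\item $x_{cv+c'w}\in Rx_v+Rx_w$ for $v,w\in W$ and $c,c'\in O$.
\item $x_w\sim\prod_{v\in W,\ \varpi v=w}x_v$ for $0\neq w\in\varpi W$, and $\varpi\sim\prod_{v\in W[\varpi]\setminus\{0\}}x_v$.
\item For every basis $v_1,\dots,v_h$ of $W$, the $x_{v_i}$ are part of a regular system of parameters.
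\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{axioms}]
By faithful flatness we may replace $R$ by the deformation ring. This is a power series ring over the ring $R_n$ of height $h$ \cite[Proposition 4.5]{Dr1}. So Theorem \ref{dreg} gives regularity and (c). Take $x_v$ to be the coordinate of the section in the formal part of $\mathcal G$. Then (a) is clear. By the definition of a level structure and Weierstrass preparation,
\[
[\varpi](T)=U(T)\prod_{a\in W[\varpi]}(T-x_a)
\]
with $U$ a unit. Moreover $x_v-x_a\sim x_{v-a}$. Substituting $T=x_v$ gives the first formula in (b), and comparing linear terms gives the second.
\end{proof}

Let $B\supset R$ be a local ring of the normalized blow-up which dominates $R$. It suffices to find a suitable chart on $B$.

\subsection{Monomial charts}

\begin{proof}[Proof of Proposition \ref{ltprop}]
Write $v\preceq w$ if $x_v\in x_wB$. This is a total preorder on $W$, because $B$ is local and each $(x_v,x_w)B$ is principal. We call its equivalence classes \emph{levels}. By (a), each set $\{v\mid v\preceq w\}$ is a submodule. By (b), we have $\varpi v\prec v$ for $v\neq0$.

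Choose $v_1,\dots,v_h$ successively, with $v_i$ minimal outside $\varpi W+Ov_1+\dots+Ov_{i-1}$. They form a basis of $W$. Put $t_i=x_{v_i}$. Given $v\neq0$, take the least $l$ with $v\in\varpi W+Ov_1+\dots+Ov_l$. Then $v_i\preceq v$ for $i\leq l$, and therefore
\begin{equation}\label{dec}
v=w+\sum_{v_i\preceq v}c_iv_i,\qquad w\in\varpi W,\quad w\preceq v.
\end{equation}
Call an element \emph{special} if it is one of the $v_i$ or lies in $\varpi W$. By \eqref{dec}, every level contains a special element.

We define $m(v)\in\N^h$ for $v\neq0$, by descending induction on the level, so that
\[
\xi_v:=x_v/t^{m(v)}\in B^\times.
\]
Let $m(v_i)$ be the $i$-th basis vector. For $0\neq w\in\varpi W$ put $m(w)=\sum_{\varpi v=w}m(v)$. This has the required property by (b), and all these $v$ have higher level than $w$. For any other $v$, let $m(v)$ be the exponent of a special element of the same level.

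Let $P\subset\Z^h$ be the saturation of the monoid generated by $\N^h$ and the differences $m(v)-m(w)$ with $0\neq v\preceq w$. Since $B$ is normal, it contains $R':=R[t^m\mid m\in P]$. By (c) and Theorem \ref{kato}(2), $m\mapsto t^m$ is a log regular chart at all primes of $R'$. Put
\[
C:=R'[\xi_v^{\pm1}\mid v\neq0]\subset B,\qquad\mathfrak p:=R'\cap\mathfrak m_B.
\]

\begin{claim}\label{one}
Only one prime $\mathfrak q$ of $C$ lies over $\mathfrak p$.
\end{claim}

\begin{proof}[Proof of Claim \ref{one}]
It suffices to show that the residue of each $\xi_v$ at such a prime lies in $\kappa(\mathfrak p)$ and does not depend on the prime. We use descending induction on the level, treating the special elements of a level first. We have $\xi_{v_i}=1$. For $0\neq w\in\varpi W$, the element $\xi_w$ is a unit of $R$ times a product of $\xi_v$ of higher level. For general $v$, (a) and \eqref{dec} give $r,r_i\in R$ with
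\[
\xi_v=r\,t^{m(w)-m(v)}\xi_w+\sum_{v_i\preceq v}r_i\,t^{m(v_i)-m(v)},
\]
where the first term is absent if $w=0$. If $w\prec v$, then $t^{m(w)-m(v)}\in\mathfrak p$ and the first term has residue zero. Otherwise $w$ is a special element of the same level as $v$, and the residue of $\xi_w$ is already known.
\end{proof}

Thus $C$ is birational over the normal ring $R'$ and quasi-finite at $\mathfrak q$. Zariski's main theorem gives $C_{\mathfrak q}=R'_{\mathfrak p}$. In this normal ring all the ideals $(x_v,x_w)$ are principal, so it dominates a local ring of the normalized blow-up. Since it is itself dominated by $B$, we get $B=R'_{\mathfrak p}$.

The chart is invertible exactly where all the $t_i$ are. Each $t_i$ vanishes only in the special fibre, and by (b) $\varpi$ is a unit times a monomial in the $t_i$. So the chart is invertible exactly where $\varpi$ is.
\end{proof}

\begin{proof}[Proof of Theorem \ref{LT}]
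Apply Proposition \ref{ltprop} to $\Spec R_n$. The group $\GL_d(O)\times O_D^\times$ permutes the divisors $E_v$, so it acts on the blow-up. Now use Theorem \ref{kato}(3).
\end{proof}

\section{The Case of the Drinfeld Tower}\label{dr}

In this section we construct a regular formal scheme $\fY_n$ with an action of $\mathbb G_m^d$, whose quotient will turn out to be $\fS_n$. Indices $i,j$ run over $\Z/d$, and $N$, $e$ are as in \eqref{Ne}.

\subsection{Parametrizations of $\X$}

Fix an $O$-embedding $\chi:O_d\to\breve O$. A function $f$ on $\X$ has \emph{weight} $w\in\Z/(q^d-1)$ if $f\circ\zeta=\chi(\zeta)^wf$ for all $(q^d-1)$-th roots of unity $\zeta\in O_d$. Over a small affine open subset $\Spf A$ we can write $\X=\Spf A[[x_0,\dots,x_{d-1}]]$, with $x_j$ of weight $q^j$. Then $\Pi_j:=x_j\circ\Pi$ has weight $q^{j+1}$, so its linear term is $c_jx_{j+1}$ for some $c_j\in A$. We number the divisors $Z_j$ so that $Z_j=\{c_j=0\}$.

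\begin{lemma}\label{ray}
Locally on $\fX$ one can choose the coordinates $x_j$, and equations $a_j$ of the $Z_j$, so that the ideal $(\Pi_0,\dots,\Pi_{d-1})$ is generated by the elements $\rho_j:=x_j^q-a_jx_{j+1}$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{ray}]
Write $q=p^f$. The group scheme $\X[\Pi]$ is an $\mathbb F_{q^d}$-vector space scheme of order $q^d$ with \'etale generic fibre. By Raynaud \cite[1.2.2, 1.4.1]{Ra}, its ring is locally
\[
A[y_l\mid l\in\Z/fd]/(y_l^p-\gamma_ly_{l+1}),\qquad y_l\text{ of weight }p^l.
\]
Its cotangent space along the zero section is $\bigoplus_l(A/\gamma_{l-1})\,dy_l$, and is also $\bigoplus_j(A/c_{j-1})\,dx_j$. Comparing weights, $\gamma_{l-1}$ is a unit if $f\nmid l$, and $(\gamma_{fj-1})=(c_{j-1})$. So the $y_{fj}$ generate the ring, and $y_{fj}^q=a_jy_{f(j+1)}$ for equations $a_j$ of the $Z_j$.

Lift $y_{fj}$ to a function of weight $q^j$ on $\X$. Its linear term is a multiple of $x_j$. At a point where $c_{j-1}$ vanishes, the coefficient is a unit, by the description of the cotangent space. At any other point we can make it a unit by adding $\Pi_{j-1}$ if necessary. So the lifts are new coordinates near any given point, and the $\rho_j$ then vanish on $\X[\Pi]$. The $A$-module $A[[x]]/(\rho_j)$ is generated by $q^d$ monomials and surjects onto the ring of $\X[\Pi]$, which is locally free of rank $q^d$. Hence the two rings agree.
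\end{proof}

\begin{lemma}\label{carry}
Let $s_i,\beta_i$ be elements of a ring with $s_i^q=\beta_is_{i+1}$. Let $x^m$ be a monomial of weight $q^j$. Then $s^m=s_j\prod_i\beta_i^{l_i}$ with $l_i\geq0$. If $x^m\neq x_j$, one can take $l_{j-1}\geq1$, so that $s^m$ is $s_{j-1}^q$ times a monomial in the $\beta_i$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{carry}]
Replace a factor $x_i^q$ by $x_{i+1}$ as long as possible. Each step preserves the weight, lowers the degree, and extracts a factor $\beta_i$ from $s^m$. We end at a non-constant monomial with all exponents below $q$. By uniqueness of the expansion in base $q$, it is $x_j$. If there was any step, the last one replaced $x_{j-1}^q$ by $x_j$.
\end{proof}

\subsection{Dilatations}

Define
\[
A':=A[b_j,u_j^{\pm1}\mid j\in\Z/d]/(a_j-u_jb_j^e).
\]
We grade it by $\Z^d$, giving $b_j$ the $j$-th basis vector as degree and putting $A$ in degree zero. Each homogeneous part is free of rank one over $A$. A change of the equations $a_j$ only rescales the $u_j$. So the $\varpi$-adic completions $\widehat A'$ glue to a formal scheme $\fY\to\fX$ with an action of $T=\mathbb G_m^d$. The $b_j$ are global functions on $\fY$, and
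\[
u:=\varpi/(b_0\cdots b_{d-1})^e
\]
is a global homogeneous unit. By Theorem \ref{omega}(1), $\fY$ is regular of dimension $2d$, and for $\emptyset\neq S\subset\Z/d$ the locus $\{b_j=0,\ j\in S\}$ is smooth over $k$ of codimension $|S|$.

For $0\leq r\leq N$ put
\[
s_{r,j}:=\Big(\prod_{i=0}^{d-1}b_{j+i}^{\,q^{d-1-i}}\Big)^{q^{N-r}},\qquad e_r:=(q^d-1)q^{N-r}.
\]
Then $e_1=e$, and
\begin{equation}\label{srel}
s_{r,j}^q=b_j^{e_r}s_{r,j+1},\qquad s_{r,j}^q=s_{r-1,j}\ \ (r\geq1),\qquad\prod_js_{0,j}=(b_0\cdots b_{d-1})^{qe/(q-1)}.
\end{equation}
Let $\V_r:=\Spf\widehat A'\langle X_0,\dots,X_{d-1}\rangle$, mapping to $\X$ by $x_j=s_{r,j}X_j$. This substitution turns power series into restricted power series, because each $s_{r,j}$ is topologically nilpotent.

By Lemma \ref{carry}, every series of weight $q^j$ becomes divisible by $s_{r,j}$. The same holds for series in two sets of variables. We apply this to the group law, the inverse and the changes of coordinates. It follows that the $\V_r$ glue to a smooth $T$-equivariant formal group scheme over $\fY$, whose fibres are affine spaces. Changes of coordinates have diagonal linear part, so $\partial/\partial X_j\mapsto\partial/\partial x_j$ defines a global isomorphism
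\begin{equation}\label{lie}
\Lie\V_r\cong\Lie\X\otimes\cO_\fY.
\end{equation}

\begin{lemma}\label{isog}
For $1\leq r\leq N$, the endomorphism $\Pi$ induces a finite locally free homomorphism $\Pi:\V_r\to\V_{r-1}$ of degree $q^d$. Its kernel $K_r$ is defined by
\begin{equation}\label{ker}
X_j^q=u_jb_j^{e-e_r}X_{j+1},\qquad j\in\Z/d.
\end{equation}
For $r\geq2$, the coefficients of this homomorphism lie in the subring generated by $A$, the $b_i$ and the $u_ib_i$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{isog}]
Write $s_j=s_{r,j}$. By \eqref{srel}, $\rho_j/s_j^q=X_j^q-u_jb_j^{e-e_r}X_{j+1}$. By Lemma \ref{ray} we have
\[
\Pi_j=\sum_iU_{ji}\rho_i,\qquad\rho_j=\sum_iU'_{ji}\Pi_i.
\]
After averaging over the roots of unity, $U_{ji}$ and $U'_{ji}$ have weight $q^{j+1}-q^{i+1}$. If $x^m$ occurs in one of them, then $x^mx_i^q$ has weight $q^{j+1}$ and differs from $x_{j+1}$. By Lemma \ref{carry}, $s^ms_i^q/s_j^q$ is a monomial in the $b$'s. So $U_{ji}s_i^q/s_j^q$ and $U'_{ji}s_i^q/s_j^q$ are restricted power series in $X$ with coefficients in $A[b]$.

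Consequently the $\Pi_j/s_{r-1,j}$ are restricted power series, and they generate the same ideal as the $\rho_j/s_j^q$. This proves that the homomorphism exists and has kernel \eqref{ker}. It also proves the last assertion, as $e>e_r$ for $r\geq2$.

The kernel is finite free of rank $q^d$. On each fibre we have a homomorphism with finite kernel between smooth connected groups of the same dimension, and such a map is faithfully flat. By the fibrewise criterion of flatness, $\V_r\to\V_{r-1}$ is a $K_r$-torsor.
\end{proof}

The group $K_1$ is given by $X_j^q=u_jX_{j+1}$, so it is \'etale. Let $\fY_1\subset K_1$ be the complement of the zero section. All the $X_j$ are units on $\fY_1$. For $1\leq r\leq N$ put
\[
\fY_r:=(\Pi^{r-1})^{-1}(\fY_1)\subset\V_r.
\]
It is open and closed in the kernel of $\Pi^r:\V_r\to\V_0$, and finite locally free over $\fY$.

\begin{lemma}\label{graded}
Over $\Spf A$, the ring of $\fY_r$ is the completion of a graded finite locally free $A'$-algebra $B'$. Its degree zero part $B'_0$ is finite locally free over $A$. We have $B'[1/\varpi]=B^\circ[b_j^{\pm1}]$, where $B^\circ$ is the ring of $\Sigma_r$ over $A[1/\varpi]$.
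\end{lemma}

\begin{proof}[Proof of Lemma \ref{graded}]
The action of $T$ grades the ring of $\fY_r$ modulo each power of $\varpi$. We obtain $B'$ by taking the limit in each degree. Each $B'_\nu$ is finite over $A$, and flat because $A'$ is free over $A$. Multiplication by the units $u_j$ identifies $B'_\nu$ with $B'_{\nu'}$ when $\nu\equiv\nu'$ modulo $e$, so $B'$ is finite over $A'$.

By Lemma \ref{ray} and \eqref{ker}, each map $K_l\to\X[\Pi]\times_\fX\fY$ is an isomorphism after inverting $\varpi$. By induction on $r$, so is the map from the kernel of $\Pi^r$ on $\V_r$ to $\X[\Pi^r]\times_\fX\fY$. It is $T$-equivariant and identifies $\fY_r$ with the points of exact order $\Pi^r$.
\end{proof}

\subsection{The Jacobian}

The main point of the paper is the following.

\begin{proposition}\label{reg}
For $1\leq r\leq N$, the formal scheme $\fY_r$ is regular. At each closed point, the $b_j$ that vanish there are part of a regular system of parameters.
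\end{proposition}

Let $G_j\in\widehat A'\langle X\rangle$ be the components of $\Pi^N:\V_N\to\V_0$. They generate the ideal $I$ of $\fY_N$ in a neighbourhood of $\fY_N$ in $\V_N$. The element $G_j$ is homogeneous of degree $-\deg s_{0,j}$.

\begin{lemma}\label{vert}
All the derivatives $\partial G_j/\partial X_i$ are divisible by $\varpi$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{vert}]
Since $N\geq3d$, the endomorphism $\Pi^N$ of $\X$ is a multiple of $\varpi^3$. It therefore pulls back invariant differentials to multiples of $\varpi^3$. Invariant differentials form a basis of all relative differentials, so $\partial(x_j\circ\Pi^N)/\partial x_i$ is divisible by $\varpi^3$. To obtain $\partial G_j/\partial X_i$ we multiply by $s_{N,i}/s_{0,j}$. By \eqref{srel}, $s_{0,j}$ divides $\varpi^2$, because $q/(q-1)\leq2$.
\end{proof}

A log derivation $(\partial,\lambda)$ extends to a derivation of $\bar A'$ by
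\[
\partial b_j=0,\qquad\partial u_j=\lambda_ju_j.
\]
This extension preserves degrees and does not depend on the equations $a_j$. Extend it further to $\bar A'[X]$ in any way. It then induces a linear form on $I/I^2$ over $\bar\fY_N$, and by Lemma \ref{vert} this form does not depend on the last choice. Since $\Pi^N$ is flat, $I/I^2$ is dual to the pull-back of $\Lie\V_0$. We obtain a global homomorphism of bundles of rank $d$,
\[
\theta:\Theta\otimes\cO_{\bar\fY_N}\longrightarrow\Lie\V_0\otimes\cO_{\bar\fY_N},\qquad\theta(\partial,\lambda)=(\partial G_j)_j.
\]

\begin{lemma}\label{origin}
The map $\theta$ is invertible at every point $y$ where all the $b_j$ vanish.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{origin}]
Let $H_j$ be the components of $\Pi^{N-1}:\V_N\to\V_1$. By \eqref{ker}, the elements $H_j^q-u_jH_{j+1}$ also generate $I$. Extend $\partial$ by $\partial X_i=0$.

By Lemma \ref{isog}, the coefficients of the $H_j$ modulo $\varpi$ lie in the subring generated by $\bar A$, the $b_i$ and the $u_ib_i$. The derivation $\partial$ maps each of these generators into the ideal $(b_0,\dots,b_{d-1})$. Hence $(\partial H_j)(y)=0$, and
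\[
\partial(H_j^q-u_jH_{j+1})(y)=-(\lambda_ju_jH_{j+1})(y).
\]
The $H_j$ are units on $\fY_N$, and the $\lambda_j$ are coordinates on the fibre of $\Theta$ at the origin. This proves the lemma.
\end{proof}

\begin{lemma}\label{every}
The map $\theta$ is invertible everywhere.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{every}]
By Lemma \ref{det} and \eqref{lie}, we may regard $\det\theta$ as a global function $\Delta$ on $\bar\fY_N$. It is homogeneous of degree $-\deg\prod_js_{0,j}$. By \eqref{srel}, the function
\[
\Delta^{q-1}u^{-q}
\]
has degree zero. It is therefore a function on the scheme $Y$ obtained by gluing the spectra of the rings $\bar B'_0$ of Lemma \ref{graded}, for $r=N$.

The scheme $Y$ is finite and flat over $\bar\fX$. So each of its irreducible components is finite and surjective over a component of $\bar\fX$. By Theorem \ref{omega}(2), it is proper over $k$ and contains a point above an origin. On each reduced component our function is thus constant, and the constant is non-zero by Lemma \ref{origin}.
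\end{proof}

\begin{proof}[Proof of Proposition \ref{reg}]
Let $y$ be a closed point of $\fY_N$, and $S=\{j\mid b_j(y)=0\}$. This set is not empty. The locus $\{b_j=0,\ j\in S\}$ in $\V_N$ is smooth over $k$. The extended log derivations kill the $b_j$, so they restrict to vector fields on this locus. By Lemma \ref{every}, the differentials of $G_0,\dots,G_{d-1}$ on it are linearly independent at $y$. Hence the $G_j$ and the $b_j$, $j\in S$, are together part of a regular system of parameters of $\V_N$ at $y$. This proves the case $r=N$.

For $r<N$, the map $\fY_N\to\fY_r$ is finite and faithfully flat. So regularity descends, both for $\fY_r$ and for its loci $\{b_j=0,\ j\in S\}$, and codimensions are preserved.
\end{proof}

\section{Proof of Theorem \ref{DR}}\label{proof}

\subsection{The normalization}

Let $B'$ be the graded algebra of Lemma \ref{graded} for $r=n$, and put $B:=B'_0$. The ring $B'$ is regular along $\varpi=0$ by Proposition \ref{reg}, and elsewhere because $B^\circ$ is regular. So $B$ is normal. It is finite and flat over $A$, and $B[1/\varpi]=B^\circ$. Hence $\Spf B$ is the part of $\fS_n$ above $\Spf A$.

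Let $f\in B^\circ$. As $B'$ is normal, $fb^{-\nu}$ lies in $B'$ if and only if its $e$-th power does, that is, if and only if $f^e\in a^\nu B$. Thus
\begin{equation}\label{J}
\mathcal J_\nu=b^\nu B'_{-\nu}.
\end{equation}

From now on we localize $B$ and $B'$ at a maximal ideal $\mathfrak m$ of $B$. Then $B$ is a local domain of dimension $d$ with residue field $k$. Let $\Lambda\subset\Z^d$ be the group of degrees of homogeneous units of $B'$. It contains $e\Z^d$. Choose a homomorphism $\lambda\mapsto w_\lambda$ from $\Lambda$ to $B'^\times$ with $\deg w_\lambda=\lambda$.

The homogeneous non-units generate an ideal $\mathfrak n$ with $B'/\mathfrak n=k[\Lambda]$. This ring is regular of dimension $d$, and $B'$ is regular of dimension $2d$ at its closed points. So $\mathfrak n/\mathfrak n^2$ is a free graded $k[\Lambda]$-module of rank $d$, and $\mathfrak n$ is generated by homogeneous elements $t_1,\dots,t_d$. By Proposition \ref{reg} we can include among them all the $b_j$ that lie in $\mathfrak n$. We call $i$ a \emph{vertical} index if $t_i$ is one of these $b_j$.

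Let $\epsilon_1,\dots,\epsilon_d$ be the standard basis of the lattice of exponents of the $t_i$, and define
\[
\delta:\Z^d\to\Z^d/\Lambda,\quad m\mapsto\deg t^m,\qquad M:=\ker\delta,\qquad Q:=M\cap\N^d.
\]
The $b_j$ outside $\mathfrak n$ are units. So the finite group $\Z^d/\Lambda$ is generated by the $\delta(\epsilon_i)$ with $i$ vertical. For $m\in M$ put $\alpha(m):=t^mw_{-\deg t^m}$. This lies in the fraction field of $B$, and in $B$ if $m\in Q$.

\begin{lemma}\label{mono}
The $B$-module $B'_\nu$ is generated by the elements $t^mw_{\nu-\deg t^m}$ with $m\in\N^d$ and $\delta(m)=\nu$ in $\Z^d/\Lambda$. The map $\alpha:Q\to B$ is a log regular chart.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{mono}]
A homogeneous element of $B'$ either is a $B$-multiple of some $w_\lambda$ or lies in $(t_1,\dots,t_d)$. Iterating, the given elements generate $B'_\nu$ modulo $(\mathfrak n^l)_\nu$ for every $l$. For $l>d(e-1)$, each monomial of degree $l$ is divisible by some $t_i^e$, which is a unit times an element of $\mathfrak m$. So $(\mathfrak n^l)_\nu\subset\mathfrak mB'_\nu$, and Nakayama's lemma gives the first assertion.

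It follows that $\mathfrak m=\sum_it_iB'_{-\deg t_i}$ is generated by $\alpha(Q\setminus\{0\})$. Since $M$ has rank $d=\dim B$, the chart is log regular.
\end{proof}

This proves (A). The chart $\alpha$ may vanish outside the special fibre, which is why a blow-up is needed.

\subsection{The blow-up}

By \eqref{J} and Lemma \ref{mono}, each $\mathcal J_\nu$ is, up to a principal factor, a monomial fractional ideal for the chart $\alpha$. Every class in $\Z^d/\Lambda$ occurs. By Theorem \ref{kato}(2), the normalized blow-up is therefore covered by the spectra of the rings $B\otimes_{\Z[Q]}\Z[P]$, where $P$ is obtained as follows. For each $\nu\in\Z^d/\Lambda$ choose $m_\nu\in\N^d$ with $\delta(m_\nu)=\nu$, taking $m_0=0$. Then $P$ is the saturation in $M$ of the monoid generated by
\[
m-m_{\delta(m)},\qquad m\in\N^d.
\]
Moreover, $P$ is a log regular chart at all primes of this ring.

Let $I$ be the set of non-vertical indices $i$ such that the $i$-th coordinate of every $m_\nu$ is zero. For $i\in I$ put $p_i:=\epsilon_i-m_{\delta(\epsilon_i)}\in P$. Let $P'\subset P$ consist of the elements whose coordinates in $I$ vanish.

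\begin{lemma}\label{split}
We have $P=P'\oplus\bigoplus_{i\in I}\N p_i$. The monoid $\alpha(P')$ is invertible exactly where $\varpi$ is.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{split}]
The coordinates of $p_i$ in $I$ are those of $\epsilon_i$. So $M$ is the direct sum of the $\Z p_i$ and the sublattice on which these coordinates vanish. Let $m\in\N^d$ have coordinates $m(i)$, and put $m':=m-\sum_{i\in I}m(i)p_i$. Then $m'\in\N^d$, its coordinates in $I$ vanish, and $\delta(m')=\delta(m)$. Hence
\[
m-m_{\delta(m)}=(m'-m_{\delta(m')})+\sum_{i\in I}m(i)p_i.
\]
This gives the decomposition for the generators, and it persists under saturation.

Up to a unit, $\varpi$ is the product of the $\alpha(e\epsilon_i)$ with $i$ vertical. So $\varpi$ is invertible wherever $\alpha(P')$ is. For the converse, it suffices to show that $\alpha(e\epsilon_i)$ divides a power of $\varpi$ for all $i\notin I$, since $eP'$ lies in the group generated by these $e\epsilon_i$. This is clear for vertical $i$. Otherwise the $i$-th coordinate of some $m_\nu$ is positive. Choose $m\in\N^d$ supported on the vertical indices with $\delta(m)=\nu$. Then
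\[
em-e\epsilon_i=e(m-m_\nu)+e(m_\nu-\epsilon_i)\in P.
\]
So $\alpha(e\epsilon_i)$ divides $\alpha(em)$, which divides a power of $\varpi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{DR}]
Part (A) was proved above. By Lemmas \ref{drop} and \ref{split}, $P'$ is a log regular chart which is invertible exactly on the generic fibre. This proves (B). The group $G^0\times O_D^\times$ preserves each $Z_j$, hence each $\mathcal J_\nu$, and so acts on the blow-up. Part (C) now follows from Theorem \ref{kato}(3).
\end{proof}

\section{Models of Projective Varieties}\label{glob}

\begin{proof}[Proof of Theorem \ref{SH}]
(A) The scheme $X_{U^p,m}$ is projective and flat over the ring of integers of a $p$-adic field, with smooth generic fibre. It carries a one-dimensional divisible module with a Drinfeld level structure. By \cite[Lemma III.4.1]{HT}, its completed strict henselizations at closed points of the special fibre are the universal deformation rings. If the Drinfeld level is trivial, the scheme is smooth. Otherwise Proposition \ref{ltprop} gives a projective toroidal model, and we apply Theorem \ref{kato}(3).

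(B) The group $\Gamma$ preserves the types of the vertices of the building and acts freely on them. So each $\fX_\eta$ is disjoint from its translates, and $\fX\to\Gamma\backslash\fX$ is a local isomorphism. By Mustafin \cite{Mu}, the quotient is the completion of a projective $\breve O$-scheme. The formal scheme $\Gamma\backslash\fS_n$ is finite over it, and the ideals $\mathcal J_\nu$ descend. By Grothendieck's existence theorem, this formal scheme and these ideals are algebraic. The normalized blow-up of their product is projective, and it is toroidal by Theorem \ref{DR}(B). We conclude by Theorem \ref{kato}(3).
\end{proof}

\begin{thebibliography}{FKS}

\bibitem[AdJ]{AdJ} D. Abramovich and A. J. de Jong, \emph{Smoothness, semistability, and toroidal geometry}, J. Algebraic Geom. 6 (1997).

\bibitem[AT]{AT} D. Abramovich and M. Temkin, \emph{Torification of diagonalizable group actions on toroidal schemes}, J. Algebra 472 (2017).

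\bibitem[BW]{BW} M. Boyarchenko and J. Weinstein, \emph{Maximal varieties and the local Langlands correspondence for $GL(n)$}, J. Amer. Math. Soc. 29 (2016).

\bibitem[CP]{CP} V. Cossart and O. Piltant, \emph{Resolution of singularities of arithmetical threefolds}, J. Algebra 529 (2019).

\bibitem[Dr1]{Dr1} V. G. Drinfeld, \emph{Elliptic modules}, Mat. Sb. 94 (1974).

\bibitem[Dr2]{Dr2} V. G. Drinfeld, \emph{Coverings of $p$-adic symmetric regions}, Funct. Anal. Appl. 10 (1976).

\bibitem[Fa]{Fa} L. Fargues, \emph{Application de Hodge--Tate duale d'un groupe de Lubin--Tate, immeuble de Bruhat--Tits du groupe lin\'eaire et filtrations de ramification}, arXiv:math/0604252.

\bibitem[FKS]{FKS} T. Fukaya, K. Kato and R. Sharifi, \emph{Toroidal compactifications of the moduli spaces of Drinfeld modules}, arXiv:2008.13376.

\bibitem[Ge]{Ge} A. Genestier, \emph{Espaces sym\'etriques de Drinfeld}, Ast\'erisque 234 (1996).

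\bibitem[HT]{HT} M. Harris and R. Taylor, \emph{The geometry and cohomology of some simple Shimura varieties}, Ann. of Math. Studies 151, 2001.

\bibitem[IT]{IT} L. Illusie and M. Temkin, \emph{Expos\'e VIII. Gabber's modification theorem (absolute case)}, Ast\'erisque 363--364 (2014).

\bibitem[Ju]{Ju} D. Junger, \emph{\'Equations pour le premier rev\^etement de l'espace sym\'etrique de Drinfeld}, arXiv:2202.01018.

\bibitem[Ka]{Ka} K. Kato, \emph{Toric singularities}, Amer. J. Math. 116 (1994).

\bibitem[Mu]{Mu} G. A. Mustafin, \emph{Nonarchimedean uniformization}, Math. USSR Sb. 34 (1978).

\bibitem[Ni]{Ni} W. Nizio\l, \emph{Toric singularities: log-blow-ups and global resolutions}, J. Algebraic Geom. 15 (2006).

\bibitem[Pa]{Pa} L. Pan, \emph{First covering of Drinfel'd upper half plane and Banach representations of $GL_2(\mathbb Q_p)$}, arXiv:1510.03006.

\bibitem[PR]{PR} G. Pappas and M. Rapoport, \emph{Toric schemes and integral models for Shimura varieties with $\Gamma_1(p)$-type level}, arXiv:2602.23245.

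\bibitem[RZ]{RZ} M. Rapoport and Th. Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Studies 141, 1996.

\bibitem[Ra]{Ra} M. Raynaud, \emph{Sch\'emas en groupes de type $(p,\dots,p)$}, Bull. Soc. Math. France 102 (1974).

\bibitem[Ta1]{Ta1} Y. Takaya, \emph{On depth-zero integral models of local Shimura varieties}, arXiv:2505.10000.

\bibitem[Ta2]{Ta2} Y. Takaya, \emph{Geometry around unramified CM points}, arXiv:2609.24667.

\bibitem[Te]{Te} J. Teitelbaum, \emph{Geometry of an \'etale covering of the $p$-adic upper half plane}, Ann. Inst. Fourier 40 (1990).

\bibitem[Va]{Va} Y. Varshavsky, \emph{$p$-adic uniformization of unitary Shimura varieties}, Publ. Math. IH\'ES 87 (1998).

\bibitem[Wa]{Wa} H. Wang, \emph{L'espace sym\'etrique de Drinfeld et correspondance de Langlands locale I}, arXiv:1401.0530.

\bibitem[We]{We} J. Weinstein, \emph{Semistable models for modular curves of arbitrary level}, Invent. Math. 205 (2016).

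\bibitem[Yo]{Yo} T. Yoshida, \emph{On non-abelian Lubin--Tate theory via vanishing cycles}, Adv. Stud. Pure Math. 58 (2010).

\end{thebibliography}
\end{document}
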